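\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\G}{\mathsf{G}_2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}

\title[Many components of the moduli space of $\G$-metrics]{A closed $7$-manifold whose moduli space of $\G$-metrics has more than $10^8$ components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a closed simply connected $7$-manifold whose moduli space of metrics with holonomy $\G$ has at least $101\,606\,400$ connected components. The metrics are twisted connected sums with homotopic $\G$-structures. Each has a unique nontrivial isometry acting trivially on third real cohomology, and this isometry survives all deformations. The components are separated by the position of the homology class of its fixed set relative to the cup product, which we compute by a wall crossing formula for real building blocks.
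\end{abstract}

\maketitle

\section{Introduction}

A $\G$-metric is a metric with holonomy equal to $\G$. The moduli space of $\G$-metrics on a closed $7$-manifold is the quotient of the space of such metrics by the full diffeomorphism group. We show that it can have a very large number of components.

\begin{theorem}\label{thm_main}
There is a closed simply connected $7$-manifold, with $b_2=32$ and $b_3=55$, whose moduli space of $\G$-metrics has at least
\[ (8!/4)^2=101\,606\,400 \]
connected components. These components are represented by twisted connected sums whose $\G$-structures are all homotopic.
\end{theorem}

Crowley, Goette and Nordstr\"om \cite{CGN} found the first disconnected $\G$ moduli spaces, using an analytic refinement $\bar\nu$ of the $\nu$-invariant of \cite{CN}. Wallis \cite{W} computed the $\xi$-invariant of \cite{CN} for the twisted connected sums (TCS) of Kovalev \cite{K} and Corti, Haskins, Nordstr\"om and Pacini \cite{CHNP2}. He obtained manifolds with two components that both contain TCS metrics. The largest number of components that we know of in the literature is three, in an example of Nordstr\"om \cite{N2}. Since $\bar\nu$ vanishes on every TCS \cite{CGN}, none of $\nu$, $\xi$, $\bar\nu$ separates any two of the components in Theorem \ref{thm_main}.

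\subsection{The invariant}

Let $\cI(g)$ be the group of isometries of a $\G$-metric $g$ that act trivially on $H^3(M;\R)$. Up to conjugacy it is constant on components of the moduli space (Proposition \ref{prop_deform}). This is the analogue of a theorem of Hassett and Tschinkel \cite{HT} on hyper K\"ahler manifolds. Generic automorphism groups are also a familiar tool for moduli of varieties of general type, see for instance \cite{FP}.

In our examples $\cI(g)$ has order two, and its fixed set $A$ consists of a $3$-sphere $A_0$ and one other component. We pair $[A]-16[A_0]$ with classes $u\in H^3(M)$. After a correction by the spin class $p_M$, the result modulo $24$ depends only on the quadratic form $X\mapsto\int_M X^2u$ on $H^2(M)$. Sixteen of these quadratic forms are preserved by every diffeomorphism (Proposition \ref{prop_rigid}). This gives sixteen residues that are constant on components.

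\subsection{The examples}

Our building blocks are real threefolds with $H^3=0$, obtained by blowing up rational curves in the elliptic K3 surfaces of van Geemen and Sarti \cite{vGS}. Resolving a reducible base locus one curve at a time is a technique of \cite{CHNP1}. Real structures on blocks were used to produce associative submanifolds in \cite{CHNP2} and by Bera \cite{B}.

The K\"ahler class on each side of the TCS can lie in any of $8!$ chambers. When it crosses a wall, the block on the other side acquires two nodes. A detour through non-real blocks avoids the nodes, so the manifold does not change. The class $[A]$ does change (Proposition \ref{prop_wall}), and our residues remember the two permutations modulo $6$.

We do not decide whether the number of components can be infinite, or even unbounded. Either would give infinitely many deformation families of closed $\G$-manifolds. Our manifold is also not $2$-connected, unlike those of \cite{W}.

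\section{Background}

Homology and cohomology have integer coefficients unless stated otherwise.

\subsection{Isometries}

A $\G$-metric $g$ on a closed manifold $M$ has finite isometry group, and determines its torsion free $\G$-structure $\varphi$ up to sign. As $[\varphi]\neq0$, the group $\cI(g)$ preserves $\varphi$. The fixed set of an involution in $\cI(g)$ is therefore an associative $3$-manifold, oriented by $\varphi$ \cite[Proposition 10.8.1]{J}.

\begin{proposition}\label{prop_deform}
Let $g'$ be a $\G$-metric sufficiently close to $g$. After pulling back $g'$ by a diffeomorphism close to the identity, $\cI(g')=\cI(g)$.
\end{proposition}

\begin{proof}
By \cite[Section 10.4]{J}, every torsion free structure near $\varphi$ is carried by a diffeomorphism near the identity into the slice $\{\varphi':\pi_7(d^*\varphi')=0\}$. Moreover, torsion free structures near $\varphi$ in this slice are determined by their cohomology classes. The slice is $\cI(g)$-invariant, so these structures are fixed by $\cI(g)$. We may thus assume $\cI(g)\subset\cI(g')$. By Ebin's slice theorem \cite{E}, the isometry group of $g'$ is conjugate to a subgroup of that of $g$. Hence $|\cI(g')|\le|\cI(g)|$.
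\end{proof}

\subsection{The TCS construction}\label{sec_tcs}

A \emph{building block} is a smooth projective threefold $Z$ with a morphism to $\PP^1$ whose fibre $\Sigma$ over $\infty$ is a smooth anticanonical K3 surface. One also requires that $-K_Z$ is primitive, that the image $N$ of $H^2(Z)\to H^2(\Sigma)$ is primitive, and that $H^3(Z)$ is torsion free. Put $V=Z\setminus\Sigma$, and let $e^{-t-i\alpha}$ be a coordinate at $\infty\in\PP^1$. We use the same letter for a truncation of $V$, with boundary $\Sigma\times S^1$.

Let $(\omega^I,\omega^J,\omega^K)$ be a hyper K\"ahler triple on $\Sigma$ such that $\omega^J+i\omega^K$ is holomorphic and $[\omega^I]$ is the restriction of a K\"ahler class on $Z$. By \cite[Theorems D and E]{HHN} there is a unique Calabi--Yau structure $(\omega,\Omega)$ on $V$ in this class that is exponentially asymptotic to
\begin{equation}\label{eq_end}
\omega_\infty=dt\wedge d\alpha+\omega^I,\qquad \Omega_\infty=(d\alpha-i\,dt)\wedge(\omega^J+i\omega^K).
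\end{equation}
It gives the $\G$-structure $d\beta\wedge\omega+\mathrm{Re}\,\Omega$ on $V\times S^1$.

Suppose that two blocks $Z_\pm$ share the smooth surface $\Sigma$, with triples $(\omega^I,\omega^J,\omega^K)$ and $(\omega^J,\omega^I,-\omega^K)$. Their TCS $M$ is obtained by gluing $V_+\times S^1$ to $V_-\times S^1$ with the two circles exchanged. It is simply connected. For large neck length $T$ it has a $\G$-metric $g_T$, whose $\G$-structure differs from the product structures by terms exponentially small in $T$, with all derivatives; see \cite{K} and \cite[Theorem 3.12]{CHNP2}. The class of $g_T$ in the moduli space depends continuously on $T$ \cite{N1}.

Suppose further that $Z_\pm\to\PP^1$ are defined over $\R$, and that conjugation acts as $-1$ on $H^2(Z_\pm)$. Assume that both conjugations restrict to the same involution of $\Sigma$, which negates $\omega^I,\omega^J$ and fixes $\omega^K$. By uniqueness, conjugation takes $(\omega,\Omega)$ to $(-\omega,\overline\Omega)$. Combining it with reflection of the external circles defines an involution $\iota$ of $M$. The cutting off and the contraction argument that produce $g_T$ are equivariant, so $\iota$ preserves the torsion free structure. Its fixed set is
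\begin{equation}\label{eq_fix}
A=\big(V_+(\R)\times\{0,\pi\}\big)\cup\big(V_-(\R)\times\{0,\pi\}\big),
\end{equation}
where each copy of $V_\pm(\R)$ is oriented by $\mathrm{Re}\,\Omega$.

\section{The building blocks}

\subsection{Construction}\label{sec_blocks}

Let $Y$ be the $\PP^1$-bundle over the Hirzebruch surface $\mathbb F_2$ with homogeneous coordinates $s\in\PP^1$, $[y:z]$ and $[x:v]$, whose classes are
\[ [s]=F,\quad [z]=P,\quad [y]=P+2F,\quad [x]=Q,\quad [v]=Q-P+4F .\]
For binary forms $a(s),b(s)$ of degrees $4$ and $8$, let $\Sigma$ be the surface
\begin{equation}\label{eq_K3}
f_\infty:=b\,x^2z+(az^2-y^2)\,xv+z^3v^2=0 ,
\end{equation}
of class $8F+P+2Q=-K_Y$. Assume that $b$ and $a^2-4b$ have simple zeros. Then the Jacobian criterion shows that $\Sigma$ is smooth. Setting $x=z=1$, we see that it is the elliptic K3 surface $(vy)^2=v(v^2+av+b)$.

The zero section is $O=\{x=z=0\}$, and $O'=\{v=z=0\}$ is a disjoint section of order two. Number the zeros $s_1,\dots,s_8$ of $b$. The fibre over $s_i$ is $E_i+E_i'$, where $E_i'=\{v=0,\ s=s_i\}$. We have
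\[ E_iE_i'=2,\qquad E_iO=E_i'O'=1,\qquad E_iO'=E_i'O=0,\qquad 2O'=2O+4F-\textstyle\sum E_i' .\]
These curves span a primitive lattice $N$ of rank $10$ \cite[Section 4]{vGS}. The restrictions of $P$ and $Q$ are $O+O'$ and $3O$. So $f_0:=bx^2z$ cuts out on $\Sigma$ the divisor $7O+O'+\sum(E_i+E_i')$.

Fix a \emph{level function} $l:\{1,\dots,8\}\to\{1,\dots,7\}$ that takes the value $7$ twice and every other value once. Blow up $Y$ successively along the following $24$ curves $C_1,\dots,C_{24}$, each regarded as a curve in the proper transform of $\Sigma$:
\begin{enumerate}
\item first $E_1',\dots,E_8'$ and $O'$;
\item then, for $j=1,\dots,7$ in turn, the curves $E_i$ with $l(i)=j$, followed by $O$.
\end{enumerate}
At each step the proper transform of $\Sigma$ is anticanonical and isomorphic to $\Sigma$, and one copy of $C_k$ is removed from the base locus of the pencil $\langle f_0,f_\infty\rangle$. The result $Z$ is thus a building block with polarizing lattice $N$. All centres are rational, so $H^3(Z)=0$. If $a$, $b$ and all $s_i$ are real, then $Z$ is real and conjugation acts as $-1$ on $H^2(Z)$.

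Write $\epsilon_k$ for the total transform of the exceptional divisor over $C_k$. We also call these classes $e_i'$, $o'$, $e_i$ and $o_1,\dots,o_7$, after their centres. Together with $F,P,Q$ they form a basis of $H^2(Z)$.

The fibre $f_0=0$ has sixteen components, of classes
\begin{equation}\label{eq_components}
\Phi_i:=F-e_i-e_i',\qquad o_j-o_{j+1},\qquad Q-o_1-o_2-o_3,\qquad P-o'-o_1 .
\end{equation}
The fibre $f_0=f_\infty$ is also reducible. It contains the proper transform $W\cong\mathbb F_2$ of $\{v=0\}$, of class $Q-P+4F-o'-\sum e_i'$. The group
\[ K:=\ker\big(H^2(Z)\to N\big)/\Z[\Sigma] \]
has rank $27-10-1=16$, and a fibre with $m$ components contributes $m-1$ to this rank. So the second fibre has two components, and there are no other reducible fibres.

\subsection{K\"ahler classes}

Define the open convex cone
\[ \cC=\{k\in N\otimes\R:\ 0<k\cdot E_i'<k\cdot F\ \text{ for all } i,\quad k^2>2(k\cdot F)^2\}. \]
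The \emph{walls} $k\cdot E_i'=k\cdot E_j'$ divide it into \emph{chambers}, whose union we call $\cC^\circ$. For $k\in\cC^\circ$, let $\rho_i(k)\in\{1,\dots,8\}$ be the position of $k\cdot E_i'$ when these eight numbers are listed in increasing order.

\begin{lemma}\label{lem_kahler}
There is an open set $\mathcal K\subset\cC^\circ$, on which $\rho$ takes all $8!$ values, whose elements are restrictions of K\"ahler classes of $Z$ for every choice of $a$, $b$ and $l$.
\end{lemma}

\begin{proof}
Choose $D\in\mathrm{Pic}\,Y$ such that $D-[v]$ and $D-F$ are base point free. Then $D-e_i'$ is base point free on the blowup $Y'$ of $Y$ in the eight curves $E_i'$. Hence $H+\sum t_i(D-e_i')$ is K\"ahler on $Y'$ whenever $H$ is K\"ahler on $Y$ and all $t_i>0$. The restrictions $k$ of these classes form an open subset of $N\otimes\R$. This subset lies in the closure of the image of the K\"ahler cone of $Z$. That image is open and convex, so it contains the subset.

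Finally $k\cdot E_i'-2t_i$ is independent of $i$, so every order occurs. Adding a large multiple of $F$ to $H$ puts $k$ in $\cC$.
\end{proof}

\subsection{Products}

Denote the coefficient of $\epsilon_k$ in $D\in H^2(Z)$ by $D_k$, and put $c_{km}=C_k\cdot C_m$.

\begin{lemma}\label{lem_triple}
If $X,D\in H^2(Z)$ and $X|_\Sigma=0$, then
\[ X\epsilon_kD=-\sum_{m>k}c_{km}(X_k-X_m)(D_k-D_m)-X_k\,(D|_\Sigma\cdot C_k). \]
\end{lemma}

\begin{proof}
For classes $D',D''$ pulled back from before the $k$th blowup, $D'D''\epsilon_k=0$ and $D'\epsilon_k^2=-D'|_\Sigma\cdot C_k$. At that stage $\Sigma$ has normal bundle $\sum_{m\ge k}C_m$, so $\epsilon_k^3=-2c_{kk}-\sum_{m>k}c_{km}$. Put $D_{<k}=D-\sum_{m\geq k}D_m\epsilon_m$. Then
\[ X\epsilon_kD=-X_k(D_{<k}|_\Sigma\cdot C_k)-D_k(X_{<k}|_\Sigma\cdot C_k)+X_kD_k\epsilon_k^3-\sum_{m>k}c_{km}X_mD_m .\]
Now substitute $D_{<k}|_\Sigma=D|_\Sigma-\sum_{m\ge k}D_mC_m$, and the same for $X$.
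\end{proof}

Solving $X|_\Sigma=0$, we find that each element of $K$ has a unique representative
\[ X=-\Big(4w+\sum p_i\Big)F+wP-\Big(w+\frac n3\Big)Q+\sum p_ie_i+\sum(p_i+w)e_i'+wo'+\sum n_jo_j . \]
Here $w,p_1,\dots,p_8,n_1,\dots,n_7$ are integers and $n:=\sum n_j$ is divisible by $3$. We use them as coordinates on $K$. The coordinate vectors of $p_i$ and $w$ are $-\Phi_i$ and $-W$.

Each $D\in H^2(Z)$ defines a quadratic form $q(D):X\mapsto-X^2D$ on $K$. Let $\cQ(Z)$ be the group of these forms. Lemma \ref{lem_triple} gives $q(o')=q(o_7)=0$ and
\begin{equation}\label{eq_forms}
\begin{aligned}
r_i:=q(e_i')&=p_i^2+2w^2, &\qquad q(e_i)&=\sum_{j\ge l(i)}(p_i-n_j)^2,\\
q(o_j)&=\sum_{l(i)>j}(p_i-n_j)^2-2\sum_{m>j}(n_j-n_m)^2 .
\end{aligned}
\end{equation}
We also have
\begin{equation}\label{eq_forms2}
q(F)=\sum n_j^2-\frac{n^2}{9}+2w^2,\qquad q(W)=-8w^2 .
\end{equation}
The first follows from $F^2=0$, $FP^2=0$ and $FPQ=FQ^2=1$. The second holds because $W^3=K_W^2=8$ and $W$ is disjoint from the divisors \eqref{eq_components}, which span $\{w=0\}$.

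\begin{lemma}\label{lem_null}
The kernel of $q$ is generated by $[\Sigma]$, $o'$ and $o_7$. The forms $w^2$, $p_i^2$, $q(e_i)$, $q(o_1),\dots,q(o_6)$ and $q(F)$ are a basis of $\cQ(Z)\otimes\Q$. Moreover $2w^2\notin\cQ(Z)$.
\end{lemma}

\begin{proof}
The $24$ listed forms are independent. Indeed, the coefficient of $p_in_7$ detects $q(e_i)$. For $i$ of level $7$, the coefficient of $p_in_j$ detects $q(o_j)$. After that, the coefficient of $n_1n_2$ detects $q(F)$. Since $b_2(Z)=27$ and $[\Sigma],o',o_7$ span a primitive sublattice of the kernel, the first two claims follow.

The sum of the coefficients of $P$ and $e_1$ vanishes on the kernel and is $-1$ on $W$. So $q(W)=-8w^2$ is primitive in $\cQ(Z)$.
\end{proof}

\section{Real matchings}

\subsection{The configuration}

Write the K3 lattice as $L=U_0\oplus U_+\oplus U_-\oplus\Delta$. The first three summands are hyperbolic planes, and $\Delta$ is the negative definite lattice $D_{16}^+$. Explicitly, take orthogonal vectors $d_1,d_1',\dots,d_8,d_8'$ of square $-1$. Then $\Delta$ consists of the vectors whose coordinates have even sum and lie all in $\Z$ or all in $\Z+\frac12$. Its roots, that is its vectors of square $-2$, are the signed sums of two basis vectors.

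Embed $N$ in $L$ in two ways, by sending $F,O$ to a basis of $U_\pm$ and $E_i'$ to $d_i\pm d_i'$. The images $N_\pm$ are primitive and mutually perpendicular, and $N_+\oplus N_-$ has finite index in $U_0^\perp$. We use signs to distinguish objects belonging to the two copies. The level functions are
\begin{equation}\label{eq_levels}
l_+=(1,2,3,4,5,6,7,7),\qquad l_-=(2,3,4,5,6,7,7,1).
\end{equation}
Fix $k_0\in U_0\otimes\R$ with positive square and irrational slope.

\begin{proposition}\label{prop_match}
Let $k_\pm\in\cC_\pm^\circ$. There is a marked K3 surface $\Sigma$ with a hyper K\"ahler triple whose classes are positive multiples of $k_+,k_-,k_0$. It has an isometric involution acting as $+1$ on $U_0$ and $-1$ on $U_0^\perp$. Let $\Sigma_\pm$ be $\Sigma$ with the complex structure for which $k_\pm$ is K\"ahler. With this involution as real structure, $\Sigma_\pm$ is a smooth real surface \eqref{eq_K3} with all $s_i$ real. The curves $O,O',E_i,E_i'$ have the classes of the same names in $N_\pm$.

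If $k_-$ instead lies on exactly one wall, with indices $i,j$, then the triple and the involution still exist. In that case $\Sigma_+$ is the minimal resolution of a real surface \eqref{eq_K3} in which $s_i=s_j$ is a double zero of $b$ and $a(s_i)\neq0$, while all other zeros of $b$ and of $a^2-4b$ are simple.
\end{proposition}

\begin{proof}
Let $k\in\cC$, and let $\delta\perp k$ be a root in a lattice of signature $(1,*)$ containing $N$. The Cauchy--Schwarz inequality in $k^\perp$ gives $(\delta\cdot F)^2\le2(k\cdot F)^2/k^2<1$. Hence
\begin{equation}\label{eq_cusp}
\delta\cdot k=0\ \Longrightarrow\ \delta\cdot F=0 .
\end{equation}

We treat $\Sigma_+$, whose Picard lattice will be $\Pi=U_0^\perp\cap k_-^\perp$. A root of $\Pi$ perpendicular to $U_+$ has the form $\delta+mF_-$ with $\delta$ a root of $\Delta$, by \eqref{eq_cusp} applied in $U_-\oplus\Delta$. We have $k_-\cdot d_i=-k_-\cdot d_i'\in(0,\frac12k_-\cdot F_-)$, so $m=0$. If $k_-\in\cC_-^\circ$, the possibilities for $\delta$ are $\pm(d_i+d_i')$, which form a root system $A_1^8$. On a wall there are also
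\begin{equation}\label{eq_newroots}
\pm(d_i-d_j),\quad\pm(d_i'-d_j'),\quad\pm(d_i+d_j'),\quad\pm(d_i'+d_j),
\end{equation}
and the system is $A_3\oplus A_1^6$. All these $\delta$ satisfy $0<|k_+\cdot\delta|<k_+\cdot F_+$. The roots of $\Pi$ perpendicular to $F_+$ are the vectors $\delta+mF_+$. By \eqref{eq_cusp}, no root of $\Pi$ is therefore perpendicular to $k_++tF_+$ for any $t\ge0$.

Surjectivity of the period map now gives the triple, and the Torelli theorem gives the involution. The class $F_+$ is nef, so it defines an elliptic fibration. Its reducible fibres are described by the root system above.

The classes $O$ and $O'$ are nonnegative on each effective root $\delta+mF_+$, hence on all fibre components. This makes them classes of sections. Indeed, either of them is represented by $\sigma+R$ with $\sigma$ a section and $R$ effective and vertical, and
\[ -2=(\sigma+R)^2=-2+\sigma R+(\sigma+R)R \]
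forces $\sigma R=R^2=0$, so $R=0$. Take $O$ as zero section. The formula for $2O'$ shows that $O'$ has order two. It meets a different component from $O$ in each reducible fibre.

The involution is $-1$ on $\Pi$, so it preserves every smooth rational curve. Thus there is a real Weierstrass equation $(vy)^2=v(v^2+av+b)$, and the reducible fibres lie exactly over the zeros of $b$, which are real. The discriminant is $b^2(a^2-4b)$, so the fibre types give the stated multiplicities.

For $\Sigma_-$ we use the isometry $\tau$ of $L$ that is $-1$ on $U_0$, exchanges $U_\pm$, and sends $d_i\mapsto d_{i+1}$, $d_i'\mapsto-d_{i+1}'$, with indices modulo $8$. Changing the marking by $\tau$ turns $\Sigma_-$ into the surface $\Sigma_+$ of the pair $(\tau k_-,\tau k_+)$.
\end{proof}

For $k_\pm\in\cC_\pm^\circ$ we obtain real blocks $Z_\pm$ with levels $l_\pm$. They give a smooth manifold $M=M(k_+,k_-)$ with an involution $\iota$. If $k_\pm\in\mathcal K_\pm$, then $M$ carries the $\iota$-invariant $\G$-metrics $g_T$. Since $l_-(i)=l_+(i+1)$, the isometry $\tau$ also turns $Z_-$ into a block of type $Z_+$. Statements about $Z_+$ therefore apply to both sides.

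\subsection{The fixed set}

The involution of $\Sigma$ is holomorphic and non-symplectic for the complex structure with K\"ahler form $\omega^K$, and its invariant lattice is $U_0$. By Nikulin \cite[Theorem 4.2.2]{Nik}, its fixed set $\Sigma(\R)$ is the disjoint union of a curve $C$ of genus $10$ and a sphere $S$. We orient them by $\omega^K$. Their classes lie in $U_0$ and satisfy $C^2=18$, $S^2=-2$, $CS=0$. In a suitable isotropic basis they are $(3,3)$ and $(-1,1)$, so
\begin{equation}\label{eq_six}
[C]-3[S]\in6L .
\end{equation}

\begin{lemma}\label{lem_fix}
The real locus $V_\pm(\R)$ has two components, one of which is a ball $B_\pm$ bounded by a copy of $S$. The fixed set $A$ has two components, exactly one of which is a $3$-sphere $A_0$. This sphere is the union of one copy of $B_+$ and one copy of $B_-$.
\end{lemma}

\begin{proof}
Each centre $C_k$ meets some other real curve of $\Sigma$ transversally in a single point. So $C_k(\R)$ is a circle that is nonzero in $H_1(\Sigma(\R);\Z/2)$, and it lies on $C$.

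The iterated circle bundle $Y(\R)$ is covered by $\R^3$, so $S$ bounds a ball $B$ in it. The surface $C$ contains the essential loop $O(\R)$, so it lies outside $B$. Hence $B$ is untouched by the blowups and gives a component of $V(\R)$.

As $Z(\R)$ is connected, every component of $V(\R)$ contains one of the four ends $C\times\{0,\pi\}$, $S\times\{0,\pi\}$. The two copies of $C$ are joined by a real fibre of the last exceptional divisor. The second copy of $S$ belongs to the same component as these, for otherwise $Z(\R)$ would be disconnected.

In \eqref{eq_fix} the pieces are glued at the four corners $(\alpha,\beta)\in\{0,\pi\}^2$. The copies of $B_+$ end at two corners with the same $\alpha$, and those of $B_-$ at two corners with the same $\beta$. At the one common corner they form $A_0$. The rest of $A$ is connected. It is not a sphere, since it contains a nonseparating copy of $C$.
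\end{proof}

\section{Wall crossing}

In this section $Z=Z_+$. As a marked real block it depends only on $k_-$. By the Gysin sequence, $\eta\mapsto S^1\times\eta$ is an isomorphism $L/N_+\to H_3(V)$, and for $\gamma\in N_-$ the cycle $\gamma\times\{\pi/2\}\subset\partial V$ bounds a $3$-chain $\Gamma$ in $V$. We choose the sign of the intersection pairing so that $\Gamma\cdot(S^1\times\eta)=\gamma\cdot\eta$.

\begin{definition}
For $k_-\in\cC_-^\circ$ and $\gamma\in N_-$ let
\[ \lambda_{k_-}(\gamma):=\Gamma\cdot\big(V(\R)-8B\big)\in\Z/12 .\]
\end{definition}

By \eqref{eq_end}, both ends of $V(\R)$ are oriented by $dt\wedge\omega^K$. Changing $\Gamma$ by $S^1\times\eta$ therefore changes the intersection number by $\pm\eta\cdot(2C+2S-8S)$. This is divisible by $12$ by \eqref{eq_six}. So $\lambda$ is well defined, and it is constant on each chamber.

For any $k_\pm\in\cC_\pm^\circ$, the manifold $M(k_+,k_-)$ has a preferred homotopy class of $\G$-structures. It is obtained by gluing the forms $d\beta\wedge\omega+\mathrm{Re}\,\Omega$, where $\omega$ is any Hermitian form that is normalized by $\Omega$ and has limit \eqref{eq_end}. If $k_\pm\in\mathcal K_\pm$, this class contains the torsion free structure.

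\begin{proposition}\label{prop_wall}
Let $k_-$ cross a single wall transversally, while $k_+\in\cC_+^\circ$ is fixed.
\begin{enumerate}
\item The diffeomorphism type of $M$, together with the homotopy class of its $\G$-structure, does not change.
\item If the crossing raises $\rho_i$ and lowers $\rho_j$, then $\lambda(\gamma)$ changes by $-2\gamma\cdot(d_i-d_j)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The family.} Let $\mathcal B$ be a small ball in the $N_+$-polarized period domain, centred at the surface $\Sigma_+$ on the wall. It carries a universal family with a real structure. The classes $F,O,O',E_m'$ persist in this family. So we may take $a,b$ and the zeros $s_m$ to be holomorphic on $\mathcal B$ and real at real points. Put $r=s_j-s_i$.

At $r=0$ the surface \eqref{eq_K3} has two nodes, at $v=0$, $s=s_i$, $y^2=az^2$. Near either one there are local coordinates $(v,m,s)$ on $Y$ in which the surface is $vm=s(s-r)$, with
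\[ E_i'=\{v=s=0\},\quad E_j'=\{v=s-r=0\},\quad E_i=\{m=s=0\},\quad E_j=\{m=s-r=0\}. \]
In these coordinates $\Omega=\kappa\,dv\wedge dm\wedge ds/(vm-s(s-r))$ for a unit $\kappa$.

Blow up $E_i'$ before $E_j'$, which makes no difference when $r\ne0$. After the first of these blowups the surfaces form a smooth family. In the chart $v=sv'$ they are $v'm=s-r$, with $E_j'=\{v'=0\}$ and $E_j=\{m=0\}$. In the chart $s=vs'$ they are $\zeta:=m-s'(vs'-r)=0$, with
\[ E_i=\{s'=0\},\qquad E_j=\{vs'=r\},\qquad\Omega=\pm\kappa\,dv\wedge ds'\wedge d\zeta/\zeta. \]
So all the remaining centres vary in smooth families except $E_j$, which acquires one node over each node of \eqref{eq_K3}. If $E_i$ is blown up before $E_j$, this merely replaces $\zeta$ by $\zeta/s'$. Blowing up $E_j$ gives the local model
\begin{equation}\label{eq_node}
vs'-\zeta\zeta'=r ,
\end{equation}
on which $\Omega$ is $\pm\kappa$ times the residue form. The singular point at $r=0$ is disjoint from $\Sigma$, so later blowups do not affect it. Thus the blocks extend over $\mathcal B$. They are smooth for $r\neq0$, and have exactly two nodes for $r=0$.

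\emph{The vanishing cycles.} Over each node of \eqref{eq_K3} lies a $(-2)$-curve. Its class $\delta$ is one of \eqref{eq_newroots}, and so is $\pm(d_i-d_j)$ modulo $N_+$. These curves are preserved by conjugation, since $\delta\perp U_0$. Hence both nodes are real, and the coordinates above can be taken real.

Let $\mathbb S\subset V$ be the vanishing $3$-sphere of \eqref{eq_node}. The residue $\pm\kappa\,dv\wedge ds/v$ of $\Omega$ has period $\pm2\pi i\kappa r$ on $\delta$, to leading order. So the periods of $\Omega$ on $S^1\times\delta$ and on $\mathbb S$ are both $\pm(2\pi i)^2\kappa r$ to leading order. In particular $\{r=0\}$ is the smooth hypersurface $\delta^\perp\subset\mathcal B$, and our real path crosses it transversally. Write $\mathbb S=S^1\times\eta$. The period of $\eta$ vanishes on that hypersurface, so $\eta$ is a rational multiple of $\delta$ in $L/N_+$. Comparing leading terms gives
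\begin{equation}\label{eq_vanishing}
\mathbb S=\pm S^1\times(d_i-d_j).
\end{equation}

\emph{Proof of (1).} Take the path to be real analytic, and complexify it to a disc with coordinate $r$. Along the real path $Z_-$ is constant, and the surfaces $\Sigma_+$ are complex structures on the fixed manifold $\Sigma_-$. Extend this to a smooth trivialization of the universal family over the disc. Now replace a short segment around $r=0$ by a half circle. The blocks along the new path are all smooth, and gluing each of them to $Z_-$ gives a smooth family of closed $7$-manifolds.

On a small half circle the holomorphic $2$-form is $C^0$-close to $\omega^J+i\omega^K$. So we can choose Hermitian forms on $V_+$, varying continuously, for which the $3$-forms of the two halves are $C^0$-close on the neck. Being a $\G$-structure is an open condition, so interpolating between them gives a homotopy.

\emph{Proof of (2).} Trivialize the family of blocks over the disc outside small balls around the two nodes, compatibly with the fibration near $\Sigma$ and with conjugation for real $r$. Transport $V(\R)$, $B$ and $\Gamma$ along the half circle. The component $B$ is disjoint from the small balls, because their real parts are connected and meet an exceptional divisor. The new real locus differs from the transported one by a multiple of each vanishing sphere.

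We compute the multiple in the model $z_1^2+z_2^2-z_3^2-z_4^2=r$, which is \eqref{eq_node} after a real linear change. Let $\Omega_0$ be the residue form, and orient $\mathbb S$ to have period $\pi^2r$. Let $R_r$ be the real locus inside the unit ball, oriented by $\Omega_0$. Conjugation reverses the ambient orientation and preserves those of $R_r$ and $\mathbb S$, so $R_r\cdot\mathbb S=0$. Hence, for $r<0$, $R_r$ is homologous with fixed boundary to a chain in the boundary of the Milnor fibre. This chain extends over the whole disc, and its period is a smooth function of $r$. For $r>0$, $R_r$ is homologous to the same chain plus $c\,\mathbb S$ for some integer $c$. Polar coordinates in $(z_1,z_2)$ and $(z_3,z_4)$ give
\[ \int_{R_r}\Omega_0=\frac{\pi^2}{2}(1-|r|). \]
Comparing the one-sided derivatives at $0$ yields $c=-1$.

So each node changes the real locus by minus its vanishing sphere, oriented to have positive period after the crossing. This statement is unaffected by reversing $r$ or multiplying $\Omega_0$ by a real unit, so it holds for $\Omega$. By \eqref{eq_end}, the period of $S^1\times(d_i-d_j)$ is a positive multiple of $k_-\cdot(d_i-d_j)$, which is positive after the crossing. By \eqref{eq_vanishing} the total change in $V(\R)$ is $-2\,S^1\times(d_i-d_j)$.
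\end{proof}

\begin{corollary}\label{cor_lambda}
There are constants $\lambda_0,c_1,\dots,c_8\in\Z/12$ such that for all $k\in\cC_-^\circ$
\[ \lambda_k(O)=\lambda_k(O')=\lambda_0,\qquad\lambda_k(E_i')=c_i+2\rho_i(k). \]
The same holds for the invariant of $Z_-$, with the same $\lambda_0$.
\end{corollary}

\begin{proof}
We have $E_i'\cdot(d_i-d_j)=-1$ and $E_j'\cdot(d_i-d_j)=1$, while $O$, $O'$ and the other $E_m'$ are perpendicular to $d_i-d_j$. This gives the formula for $E_i'$, and shows that $\lambda_k(O)$ and $\lambda_k(O')$ are independent of $k$.

Let $\theta$ be the isometry of $N_-$ exchanging $O\leftrightarrow O'$ and $E_i\leftrightarrow E_i'$. It preserves $\cC_-^\circ$. The group $N_-^*/N_-$ is generated by the classes $\frac12(E_i'-E_j')$, so $\theta$ acts trivially on it. Hence $\theta$ extends to $L$ by the identity on $U_0\oplus N_+$. The blocks of $k$ and $\theta k$ then differ only in their marking, so $\lambda_{\theta k}(O')=\lambda_k(O)$. The last claim follows by applying $\tau$.
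\end{proof}

\section{Topology of the TCS}

\subsection{Cohomology of $M$}

We use the Mayer--Vietoris description of \cite[Theorem 4.8]{CHNP2}. In our case $H^2(M)=K_+\oplus K_-$, where classes in $K_\pm$ have compact support in $V_\pm\times S^1$, and
\begin{equation}\label{eq_H3}
H^3(M)\cong\Z\oplus L/(N_+\oplus N_-)\oplus H^2(V_+)\oplus H^2(V_-).
\end{equation}
Thus $b_2=32$ and $b_3=1+2+26+26=55$.

The generators of $H^3(M)$ are as follows. For $\eta\in L$ there is the \emph{neck class} dual to $\eta\times T^2$. For $D\in H^2(Z_-)$, take a dual $4$-cycle that is a product near $\Sigma$, and cut it off at $\partial V_-$. Place it in $V_-\times\{\pi/2\}$, and close it up with $\Gamma\times S^1\subset V_+\times S^1$, where $\Gamma$ bounds $D|_\Sigma$. Call the dual class $u(D)$. It is defined modulo neck classes. It restricts to $D\cup[d\alpha/2\pi]$ on $V_-\times S^1$, and on the other half it is pulled back from $V_+$. Define $u(D)$ for $D\in H^2(Z_+)$ symmetrically. The first summand of \eqref{eq_H3} is generated by $u([\Sigma])$.

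For $u\in H^3(M)$ let $q_u$ be the form $X\mapsto-\int_MX^2u$ on $H^2(M)$, and let $\cQ(M)$ be the group of these forms. Neck classes give zero, and $q_{u(D)}=q(D)$. Hence
\[ \cQ(M)=\cQ(Z_+)\oplus\cQ(Z_-). \]
The spin class $p_M=\frac12p_1(M)$ is obtained by patching $-c_2(Z_\pm)$ \cite[Proposition 4.20]{CHNP2}. So it pairs to zero with neck classes, and $\int_Mu(D)p_M=-c_2(Z_\pm)D$.

Dually, $H_2(V_\pm)$ is the annihilator of $[\Sigma]$ in $H_2(Z_\pm)$, and $H_2(M)=(H_2(V_+)\oplus H_2(V_-))/L$. The elements of $H_2(V_\pm)$ that become torsion in $M$ are those annihilating $K_\pm$. They form $N_\pm^*$, and each of $N_\pm^*/N_\pm$ maps isomorphically onto the torsion of $H_2(M)$. Sending $\eta$ to $\{m:\eta\cdot E_m'\text{ is odd}\}$ identifies $N^*/N$ with the even subsets of $\{1,\dots,8\}$ up to complement.

Let $t_{ij}\in H_2(M)$ be the class of $\frac12(E_i'-E_j')$. It is the same for both sides, because the two vectors add up to $d_i-d_j\in L$. It determines the pair $\{i,j\}$.

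\begin{lemma}\label{lem_torsion}
For either sign and $i\ne j$, the torsion subgroup of $\Phi_i^\pm H^3(M)+\Phi_j^\pm H^3(M)\subset H^5(M)\cong H_2(M)$ is $\{0,t_{ij}\}$.
\end{lemma}

\begin{proof}
The group is the image of $\Phi_iH^2(Z)+\Phi_jH^2(Z)\subset H_2(V)$. These curve classes pair to zero with $e_m'$ for $m\neq i,j$. So a torsion element corresponds to a subset of $\{i,j\}$.

Conversely, regard $\Phi_i(7e_i'-e_i-\sum_m o_m)$ as a functional on $D\in H^2(Z)$. By Lemma \ref{lem_triple}, modulo $N$ it is $7$ times the difference of the coefficients of $e_i'$ and $e_i$ in $D$, plus terms independent of $i$. Subtracting the same expression for $j$ gives $-\frac72(E_i'-E_j')$ modulo $N$, which represents $t_{ij}$.
\end{proof}

\subsection{Rigidity of the cup product}

The description above is the same for all $k_\pm$.

\begin{proposition}\label{prop_rigid}
Every diffeomorphism $M(k_+,k_-)\to M(k_+',k_-')$ preserves each of the sixteen forms $r_i^\pm=(p_i^\pm)^2+2(w^\pm)^2$.
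\end{proposition}

\begin{proof}
The diffeomorphism induces an automorphism $\psi$ of $K_+\oplus K_-$ that preserves $\cQ(M)$. For $X\in H^2(M;\Q)$, let $\Lambda(X)$ be the space of linear forms $q(X,\cdot)$ with $q\in\cQ(M)\otimes\Q$. In Steps 1 to 3 we work over $\Q$, and renumber each side so that $l(i)=\min(i,7)$.

\emph{Step 1. Forms of rank one.} Such a form belongs to one side. We claim that it is a multiple of the square of one of
\begin{equation}\label{eq_list}
w,\qquad p_1,\dots,p_8,\qquad p_7-n_7,\qquad p_8-n_7,\qquad p_1-n/9 .
\end{equation}
All these squares occur, by \eqref{eq_forms} and \eqref{eq_forms2}. By Lemma \ref{lem_null} a general form is
\[ cw^2+\sum\mu_i'p_i^2+\sum\mu_iq(e_i)+\sum_{j\le6}\kappa_jq(o_j)+\kappa\Big(\sum n_j^2-n^2/9\Big). \]
It has no mixed terms involving $w$ and no terms $p_ip_m$ with $i\ne m$. Suppose it is a multiple of $\ell^2$, with $\ell$ not proportional to $w$. Then $\ell$ does not involve $w$, and involves at most one $p_i$.

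The coefficient of $p_mn_j$ is $-2\mu_m$ if $j\ge l(m)$, and $-2\kappa_j$ otherwise. One of $p_7,p_8$ is absent from $\ell$, so all $\kappa_j$ vanish. Also $\mu_m=0$ for $m\ne i$. The part of the form in the variables $n_j$ is now
\[ \kappa\sum n_j^2+\mu_i\sum_{j\geq l(i)}n_j^2-\kappa n^2/9 . \]
If $\kappa\neq0$, this has rank at most one only when $i=1$ and $\mu_1=-\kappa$. If $\kappa=0$, we need $\mu_i=0$ or $l(i)=7$. This gives \eqref{eq_list}.

\emph{Step 2. The lines of $\Phi_7$ and $\Phi_8$.} The only linear relation in \eqref{eq_list} is among the four forms spanning $\mathcal U=\langle p_7,p_8,n_7\rangle$. So $\psi$ permutes $\mathcal U^+$ and $\mathcal U^-$.

We have $\Lambda(\Phi_7-\Phi_8)\subset\mathcal U$. Conversely suppose $\Lambda(X)\subset\mathcal U$. The form $w^2+\sum p_i^2+q(e_1)$ is positive definite on $K$, so $X$ has no component on the other side. The forms $w^2$ and $p_i^2$ show that $w$ and $p_1,\dots,p_6$ vanish on $X$. Then $q(e_1)(X,\cdot)=\sum n_j(X)(n_j-p_1)$ forces all $n_j(X)=0$, and $q(o_1)(X,\cdot)$ forces $p_7(X)+p_8(X)=0$. So $X$ is a multiple of $\Phi_7-\Phi_8$.

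Next, the solutions of $X^2=(\Phi_7-\Phi_8)^2$ in $H^4(M;\Q)$ are exactly $\pm\Phi_7\pm\Phi_8$. This is seen by evaluating $w^2$, $p_i^2$ and $q(e_1)$ for both sides. Taking sums and differences of solutions, we conclude that $\psi$ permutes the four lines spanned by $\Phi_7^\pm,\Phi_8^\pm$.

\emph{Step 3. Levels.} By \eqref{eq_forms} and \eqref{eq_forms2},
\[ \Lambda(\Phi_i)=\langle p_i,\,n,\,n_1,\dots,n_{l(i)-1}\rangle,\qquad\Lambda(W)=\langle w\rangle. \]
The classes having zero product with all of $\Phi_7^\pm,\Phi_8^\pm$ are therefore spanned by $\Phi_1^\pm,\dots,\Phi_6^\pm,W^\pm$. On this space $\cQ(M)\otimes\Q$ restricts to the space of all diagonal forms, so $\psi$ permutes these lines as well. We have $\dim\Lambda(\Phi_i)=l(i)+1$ and $\dim\Lambda(W)=1$. Two of the spaces $\Lambda(\Phi_i^\pm)$ meet nontrivially exactly when they belong to the same side. So $\psi$ permutes the classes $\Phi_i^\pm$ up to sign, preserves their levels, and either preserves or exchanges the sides.

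\emph{Step 4. The permutation is trivial.} Return to the numbering \eqref{eq_levels}. By Lemma \ref{lem_torsion}, $\psi$ acts on the indices of the two sides by the same permutation. The eight pairs $(l_+(i),l_-(i))$ are distinct, and they include $(1,2)$ but not $(2,1)$. So $\psi$ preserves the sides and fixes each $\Phi_i^\pm$ up to sign.

\emph{Step 5. The forms $r_i$.} The linear form $\psi^*p_i$ is integral and proportional to a member of \eqref{eq_list}, and it takes the value $\pm1$ on $\Phi_i$. The form $p_i-n/9$ is not integral, as one sees on $Q-o_1-o_2-o_3$. So $\psi^*r_i=\ell^2+2\tilde w^2$, where $\tilde w$ is $w^+$ or $w^-$, and $\ell$ is either $p_i$ or, if $l(i)=7$, possibly $p_i-n_7$. In the latter case $\ell^2=q(e_i)\in\cQ(M)$. Since $2w^2\notin\cQ(Z_\pm)$, the condition $\psi^*r_i\in\cQ(M)$ excludes this case. It also forces $\tilde w$ to belong to the same side as $p_i$.
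\end{proof}

\section{Separating the components}

\subsection{The isometry group}

\begin{proposition}\label{prop_group}
Suppose that $k_\pm\in\mathcal K_\pm$ lies in no proper rational subspace of $N_\pm\otimes\R$. Then $\cI(g_T)=\{1,\iota\}$ for all large $T$.
\end{proposition}

\begin{proof}
The involution $\iota$ negates $H^2(V_\pm)$, $d\alpha$ and $d\beta$, and fixes $U_0$. So it acts trivially on each graded piece of \eqref{eq_H3} over $\R$. As it has finite order, $\iota\in\cI(g_T)$.

By Proposition \ref{prop_deform}, the order $m$ of $\cI(g_T)$ is independent of $T$ for large $T$. Suppose that $h_T\in\cI(g_T)\setminus\{1,\iota\}$ for a sequence $T\to\infty$. The pointed limits of $(M,g_T)$ are $V_\pm\times S^1$ and the cylinder $\R\times T^2\times\Sigma$. So $h_T$ takes a given compact part of $V_+\times S^1$ into a bounded part of one of the two halves. This must be the same half, because $h_T$ preserves each form $q_u$ and so cannot take $K_+$ into $K_-$. The same applies to $V_-$. After passing to a subsequence, $h_T$ therefore converges on each $V_\pm\times S^1$ to an automorphism of the $\G$-structure.

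The limit on $V_+\times S^1$ is the product of an isometry $h$ of $V_+$ and a map $\beta\mapsto\pm\beta+\beta_0$. Replacing $h_T$ by $\iota h_T$ if necessary, we may take the sign to be positive. Then $h$ preserves $\omega$ and $\Omega$. It descends to an automorphism of the base $\mathbb C$. The two reducible fibres have different numbers of components, so this automorphism has two fixed points and is the identity.

Thus $h$ acts on every fibre near infinity, preserving its K\"ahler class and holomorphic $2$-form. The action on $L$ is independent of the fibre, and so fixes $k_+$, $k_-$ and $k_0$. By the irrationality assumptions this action is trivial, and $h$ is the identity by the Torelli theorem. So the limit is the translation of $\beta$ by $\beta_0$, where $m\beta_0=0$ in $S^1$.

By the same compactness, at each point of the neck far from its ends $h_T$ is uniformly close to an isometry of the cylinder of order dividing $m$. Among such isometries the translations of $T^2$ are isolated. So $h_T$ is close to the same translation along the whole neck. The argument above then applies on $V_-\times S^1$ with positive sign, and shows that the limit there is a translation of $\alpha$. Hence $\beta_0=0$.

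So $h_T$ converges smoothly to the identity on compact subsets of $V_+\times S^1$. For large $T$ it fixes the centre of mass of an orbit. Its derivative there has order dividing $m$ and is close to the identity. Thus $h_T=1$, a contradiction.
\end{proof}

\subsection{The invariant}

Let $g=g_T$ be as in Proposition \ref{prop_group}. Then $A$ and $A_0$ are determined by $g$. The cycle dual to $u(D)$ meets $A$ only in its part $\Gamma\times S^1$. There $A$ consists of two copies of $V(\R)$, and $A_0$ of one copy of $B$. So for $D\in H^2(Z_\pm)$
\begin{equation}\label{eq_pairing}
\big\langle u(D),[A]-16[A_0]\big\rangle=2\lambda_{k_\pm}(D|_\Sigma)\pmod{24}.
\end{equation}
The neck class of $\eta$ pairs with $[A]-16[A_0]$ to give $\pm\eta\cdot(4C+4S-16S)$. This is divisible by $24$ by \eqref{eq_six}. Recall also that $p_M$ is even \cite{CN}.

\begin{lemma}\label{lem_J}
There is a unique $c\in\Z/12$ for which
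\[ \big\langle u,[A]-16[A_0]\big\rangle-c\int_Mu\,p_M\ \in\Z/24 \]
depends only on $q_u$. It is the constant $\lambda_0$ of Corollary \ref{cor_lambda}.
\end{lemma}

\begin{proof}
By Lemma \ref{lem_null}, the classes with $q_u=0$ are generated by the neck classes, $u([\Sigma])$, and the classes $u(o')$, $u(o_7)$ of the two sides. The expression vanishes on neck classes. It vanishes on $u([\Sigma])$ because $c_2(Z)\cdot\Sigma=24$.

The blowup formula gives $c_2(Z)\cdot o_7=O^2=-2$. Likewise $c_2(Z)\cdot o'=-2$, since $O'$ is disjoint from all later centres and could have been blown up last. By \eqref{eq_pairing} and Corollary \ref{cor_lambda}, the expression equals $2\lambda_0-2c$ on each of these four classes.
\end{proof}

\begin{definition}
Let $J_g:\cQ(M)\to\Z/24$ be the homomorphism given by Lemma \ref{lem_J}.
\end{definition}

Replacing $\varphi$ by $-\varphi$ reverses the orientations of $M$, $A$ and $A_0$. This negates both $q_u$ and the expression in Lemma \ref{lem_J}, so $J_g$ depends only on the metric.

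\begin{proof}[Proof of Theorem \ref{thm_main}]
By Lemma \ref{lem_kahler}, each of the $(8!)^2$ pairs of chambers contains a pair $(k_+,k_-)$ satisfying the hypothesis of Proposition \ref{prop_group}. Choose a metric $g=g_T$ for each. By Proposition \ref{prop_wall}(1), applied on both sides, all these metrics live on one smooth manifold and their $\G$-structures are homotopic.

Suppose that two of them lie in the same component of the moduli space. By Proposition \ref{prop_deform}, there is a diffeomorphism that conjugates their involutions and either preserves the orientations of $M$, $A$ and $A_0$ or reverses them all. It identifies the two homomorphisms $J$. By Proposition \ref{prop_rigid}, the two metrics then have the same sixteen values $J_g(r_i^\pm)$.

Since $r_i=q(e_i')$ and $e_i'|_\Sigma=E_i'$, equation \eqref{eq_pairing} and Corollary \ref{cor_lambda} give
\[ J_g(r_i^\pm)=4\rho_i(k_\pm)+c_i^\pm\pmod{24}, \]
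with constants $c_i^\pm$ independent of $k_+$ and $k_-$. So the component determines every $\rho_i(k_\pm)$ modulo $6$.

Among $1,\dots,8$ the only coincidences modulo $6$ are $1\equiv7$ and $2\equiv8$. The $8!$ permutations therefore have $8!/4=10\,080$ distinct reductions. The two sides can be chosen independently, which gives $10\,080^2$ components.
\end{proof}

\begin{thebibliography}{99}

\bibitem{B} G. Bera, \emph{Associative submanifolds in twisted connected sum $G_2$-manifolds}, arXiv:2209.00156.

\bibitem{CHNP1} A. Corti, M. Haskins, J. Nordstr\"om and T. Pacini, \emph{Asymptotically cylindrical Calabi--Yau 3-folds from weak Fano 3-folds}, Geom. Topol. \textbf{17} (2013), 1955--2059.

\bibitem{CHNP2} A. Corti, M. Haskins, J. Nordstr\"om and T. Pacini, \emph{$G_2$-manifolds and associative submanifolds via semi-Fano 3-folds}, Duke Math. J. \textbf{164} (2015), 1971--2092.

\bibitem{CGN} D. Crowley, S. Goette and J. Nordstr\"om, \emph{An analytic invariant of $G_2$ manifolds}, Invent. Math. \textbf{239} (2025), 865--907.

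\bibitem{CN} D. Crowley and J. Nordstr\"om, \emph{New invariants of $G_2$-structures}, Geom. Topol. \textbf{19} (2015), 2949--2992.

\bibitem{E} D. Ebin, \emph{The manifold of Riemannian metrics}, Proc. Sympos. Pure Math. \textbf{15}, Amer. Math. Soc., 1970, 11--40.

\bibitem{FP} B. Fantechi and R. Pardini, \emph{Automorphisms and moduli spaces of varieties with ample canonical class via deformations of abelian covers}, arXiv:alg-geom/9410006.

\bibitem{vGS} B. van Geemen and A. Sarti, \emph{Nikulin involutions on K3 surfaces}, Math. Z. \textbf{255} (2007), 731--753.

\bibitem{HHN} M. Haskins, H.-J. Hein and J. Nordstr\"om, \emph{Asymptotically cylindrical Calabi--Yau manifolds}, J. Differential Geom. \textbf{101} (2015), 213--265.

\bibitem{HT} B. Hassett and Y. Tschinkel, \emph{Hodge theory and Lagrangian planes on generalized Kummer fourfolds}, Mosc. Math. J. \textbf{13} (2013), 33--56.

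\bibitem{J} D. Joyce, \emph{Compact manifolds with special holonomy}, Oxford University Press, 2000.

\bibitem{K} A. Kovalev, \emph{Twisted connected sums and special Riemannian holonomy}, J. Reine Angew. Math. \textbf{565} (2003), 125--160.

\bibitem{Nik} V. Nikulin, \emph{Factor groups of groups of automorphisms of hyperbolic forms with respect to subgroups generated by 2-reflections. Algebrogeometric applications}, J. Soviet Math. \textbf{22} (1983), 1401--1475.

\bibitem{N1} J. Nordstr\"om, \emph{Deformations of glued $G_2$-manifolds}, arXiv:0809.4055.

\bibitem{N2} J. Nordstr\"om, \emph{Extra-twisted connected sum $G_2$-manifolds}, arXiv:1809.09083.

\bibitem{W} D. Wallis, \emph{Disconnecting the moduli space of $G_2$-metrics via $U(4)$-coboundary defects}, arXiv:1808.09443.

\end{thebibliography}

\end{document}
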